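\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Exponential mixing for stochastic transport equations with singular drift:
Applications to Sobolev stochastic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
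\maketitle

\begin{abstract}
Let $b$ be a square integrable, divergence-free vector field on the torus
$\T^d$, and let $B$ be a $d$-dimensional Brownian motion. We prove that the
stochastic transport equation
\[
du+b\cdot\nabla u\,dt+\sqrt{2\kappa}\,\nabla u\circ dB_t=0
\]
mixes exponentially fast, almost surely, \emph{if and only if the values of $b$
do not lie in an affine hyperplane}. In two dimensions the only exceptions are
shear flows. The mixing rate is at least a constant times
$\min(\kappa,\kappa^{-1})$, uniformly in an added molecular diffusivity. The
resulting bound on the mixing time has the exact order in $\kappa$ for every
planar field of zero mean that is not a shear flow.

When $b$ is bounded and measurable, the equation
$dX_t=b(X_t)\,dt+\sqrt{2\kappa}\,dB_t$ generates a cocycle of Sobolev
diffeomorphisms. We show that its top Lyapunov exponent is positive if and only
if $b$ is not an iterated shear. Neither criterion involves regularity, bracket
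or controllability hypotheses.
\end{abstract}

\noindent\emph{MSC:} 60H10, 60H15, 37H15, 37A25, 35H20, 76F25.\\
\emph{Key words:} stochastic transport equation, measurable drift, exponential
mixing, Lyapunov exponents, hypocoercivity.

\section{Introduction}\label{sec1}

\subsection*{An overview}

Let $b$ be a time-independent, divergence-free vector field on
$\T^d=\R^d/2\pi\Z^d$, $d\ge2$. We study the long-time behaviour of the
stochastic differential equation (SDE)
\begin{equation}\label{SDE}
dX_t=b(X_t)\,dt+\sqrt{2\kappa}\,dB_t
\end{equation}
and of the Stratonovich transport equation
\begin{equation}\label{STE}
du+b\cdot\nabla u\,dt+\sqrt{2\kappa}\,\nabla u\circ dB_t=\nu\Delta u\,dt .
\end{equation}
Here $\kappa>0$ and $0\le\nu\le1$, and the main case is $\nu=0$. The paper has
two main results.
\begin{itemize}
\item A classification of the drifts $b\in L^2$ for which \eqref{STE} mixes.
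Mixing is exponentially fast \emph{exactly when no nontrivial linear combination
of the components of $b$ is constant}. Otherwise it is at best polynomial. The
rate is explicit in $\kappa$ and independent of $\nu$.
\item A classification of the bounded measurable drifts for which the Sobolev
flow of \eqref{SDE} is chaotic. The top Lyapunov exponent is positive
\emph{exactly when $b$ is not an iterated shear}.
\end{itemize}

Neither ingredient of \eqref{STE} needs to mix by itself. The noise is a rigid
translation, and a steady planar flow of zero mean conserves its stream function.
In the frame that moves with the noise, \eqref{STE} reads
\begin{equation}\label{frame}
\partial_tv+b\bigl(x+\sqrt{2\kappa}B_t\bigr)\cdot\nabla v=\nu\Delta v .
\end{equation}
The first result thus says that Brownian shaking of any strength turns every
steady incompressible flow of finite energy into an exponential mixer, apart from
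one linear obstruction.

The proof shows that the two-point motion of \eqref{SDE} has a spectral gap in the
unweighted space $L^2(\T^d\times\T^d)$. After a Fourier expansion in the position
of the first point, the rough drift acts on the separation of the two points
through a family of \emph{smooth} vector fields. Finitely many of these control
all the others, with a loss of one derivative, and the noise supplies that
derivative.

\subsection*{Background and statement of results}

Strong well-posedness of \eqref{SDE} for bounded measurable $b$ is due to Zvonkin
\cite{Zv} and Veretennikov \cite{Ve}. Flandoli, Gubinelli and Priola \cite{FGP}
found that the noise also restores well-posedness of the transport equation with
a H\"older drift. Mohammed, Nilssen and Proske \cite{MNP} proved that a bounded
measurable drift still generates a cocycle of Sobolev diffeomorphisms $\phi_t$,
and they solved the transport equation by the formula $u_0\circ\phi_t^{-1}$.
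Their theorem makes it possible to put to singular equations the questions of
smooth random dynamics (cf.\ \cite{MS}). Their estimates show that nearby
trajectories separate at most exponentially fast. We determine when trajectories
do separate exponentially, and when the transported quantity is mixed.

For smooth coefficients there are well-known sufficient conditions. Criteria of
Furstenberg type for a positive exponent were given by Carverhill \cite{Ca} and
Baxendale \cite{Ba}. Building on \cite{BS}, Dolgopyat, Kaloshin and Koralov
\cite{DKK} obtained almost sure exponential mixing under H\"ormander conditions on
the two-point and projective motions. Bedrossian, Blumenthal and Punshon-Smith
carried this program to the stochastic Navier--Stokes equations, with
applications to enhanced dissipation and Batchelor's law \cite{BBP1,BBP2,BBP3}.
See also \cite{BCG,GY}. These arguments need differentiable coefficients, together
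with bracket or controllability conditions that are checked model by model. Lower
bounds for exponents of smooth SDEs have been obtained from hypoelliptic
regularity \cite{BBP4} and with computer assistance \cite{BCLR}. Exponents of
deterministic DiPerna--Lions flows are studied in \cite{BCJ}.

Equation \eqref{SDE} is a degenerate case of this theory, because the noise does
not act on the separation of two particles. The closest earlier work is that of
Navarro-Fern\'andez and Seis \cite{NS}. They proved exponential mixing for
\eqref{frame}, uniformly in $\nu$, when $b$ is the standard planar cellular flow.
The idea of applying hypocoercivity to the two-point equation is theirs. They use
Villani's commutator method, which differentiates the drift and relies on its
explicit form.

Suppose that $b\in L^2$ and that $\xi\cdot b$ is nonconstant for every
$\xi\in\R^d\setminus\{0\}$. We prove in Theorem~\ref{main} that
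\[
\E\,|\langle u_t,g\rangle|^2\le 2\exp\Bigl(-\frac{c\,\kappa\,t}{(1+\kappa)^2}\Bigr)
\|u_0\|_{L^2}^2\|g\|_{L^2}^2
\]
for all $u_0,g$ of zero mean, where $c>0$ depends only on $b$. Almost sure
exponential decay of negative Sobolev norms follows. The theorem also shows that
the hypothesis is necessary, and it identifies the drifts that mix at all. To our
knowledge the result is new even for trigonometric polynomials $b$. It includes
smooth fields for which the bracket conditions fail. An example is
$b=(\sin x_2,\sin x_1,\cos x_1)$, for which a separation of the form $(0,0,z_3)$
never changes.

For bounded $b$ we combine our estimate with those of \cite{MNP}. This gives
two-sided bounds for the top Lyapunov exponent (Theorem~\ref{lyap}), a dissipation
time of order $\log(1/\nu)$, and the cumulative form of Batchelor's law
(Corollary~\ref{batchelor}). We do not treat compressible or time-dependent
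drifts, and we do not construct invariant manifolds.

The modified energy that we use is of the type introduced by Dolbeault, Mouhot and
Schmeiser \cite{DMS}. Poincar\'e inequalities for the Fourier spectrum of a
transported scalar appear in \cite{LTZ} for velocity fields that are white in
time. Deducing a positive exponent from an $L^2$ spectral gap is an idea from the
theory of random matrix products \cite{Fu,Vi}.

Section~\ref{sec2} contains the mixing theorem and its proof. Section~\ref{sec3}
applies the main estimate to the Sobolev flow. The Appendix states the theorem of
Rothschild and Stein that we need, and proves that \eqref{STE} is well posed for
$b\in L^2$.

\section{Exponential mixing for the stochastic transport equation}\label{sec2}

We give the torus its normalized Lebesgue measure. The norm and inner product of
complex $L^2$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and $L^2_0$ is the
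subspace of functions of zero mean. The dot product of complex vectors is
bilinear. Put $e_m(x)=e^{im\cdot x}$ and $\hat u(m)=\langle u,e_m\rangle$. The
space $H^s$ consists of distributions of zero mean, with
$\|u\|_{H^s}^2=\sum_{m\ne0}|m|^{2s}|\hat u(m)|^2$. The filtration is the augmented
one of $B$.

In this section $b\in L^2(\T^d;\R^d)$ is divergence-free, so that
\[
b=\sum_{l\in\Z^d}a_le_l,\qquad a_{-l}=\overline{a_l},\qquad a_l\cdot l=0 .
\]
Unless we say otherwise, the constants $c,C>0$ depend only on $b$ and $d$.

\begin{definition}\label{weak}
Let $u_0\in L^\infty(\T^d)$. A \emph{weak solution} of \eqref{STE} is a bounded,
progressively measurable process $u_t(x)$, starting from $u_0$, whose Fourier
coefficients are continuous in $t$ and satisfy
\begin{equation}\label{ito}
d\hat u_t(m)=-\bigl[(\kappa+\nu)|m|^2\hat u_t(m)
+i\langle(m\cdot b)u_t,e_m\rangle\bigr]dt-i\sqrt{2\kappa}\,\hat u_t(m)\,m\cdot dB_t .
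\end{equation}
\end{definition}

This is the It\^o form of \eqref{STE}, tested against $e_m$. By Lemma~\ref{wp} in
the Appendix there is a unique weak solution, and almost surely
$\|u_t\|\le\|u_0\|$ for all $t$. Apply this to trigonometric polynomials with
rational coefficients and extend by continuity. On an event of probability one we
obtain linear contractions $S_t$ of $L^2$ which preserve the mean, and
$S_tu_0$ is the weak solution for each bounded $u_0$.

\begin{definition}\label{classes}
The field $b$ is \emph{nondegenerate} if $\xi\cdot b$ is not a.e.\ constant for
any $\xi\in\R^d\setminus\{0\}$. It is an \emph{iterated shear} if, in some
orthonormal coordinates $y_1,\dots,y_d$ of $\R^d$, its $i$th component depends only
on $y_1,\dots,y_{i-1}$ for each $i$.
\end{definition}

The first component of an iterated shear is constant, so iterated shears are
degenerate. The main result of the paper is the following.

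\begin{theorem}\label{main}
Let $b\in L^2(\T^d;\R^d)$ be divergence-free.
\begin{enumerate}
\item[\rm(i)] Suppose that $b$ is nondegenerate. There is $c\in(0,1]$ such that,
with $\lambda=c\kappa/(1+\kappa)^2$,
\begin{equation}\label{gap}
\E\,|\langle S_tu_0,g\rangle|^2\le2e^{-\lambda t}\|u_0\|^2\|g\|^2
\end{equation}
for all $\kappa>0$, $\nu\in[0,1]$, $t\ge0$ and $u_0,g\in L^2_0$. Moreover, for
each $\kappa$ and $\nu$ there is a random variable $\Theta$ with
$\E\Theta^2\le C/\lambda$ such that, almost surely,
\begin{equation}\label{as}
\|S_tu_0\|_{H^{-s}}\le\Theta\exp\Bigl(-\frac{s\lambda t}{4(d+3)}\Bigr)\|u_0\|_{H^s}
\end{equation}
for all $t\ge0$, $s\in(0,1]$ and $u_0\in H^s$.
\item[\rm(ii)] Suppose that $b$ is degenerate and $\nu=0$. For each $s>0$ there is
$c_s>0$ such that, almost surely,
$\|S_t\|_{H^s\to H^{-s}}\ge c_s\,t^{-2ds}$ for all $t\ge1$.
\item[\rm(iii)] Let $\nu=0$. Then $\E\|S_tu_0\|_{H^{-1}}^2\to0$ as $t\to\infty$
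for every $u_0\in L^2_0$ if and only if $m\cdot b$ is nonconstant for every
$m\in\Z^d\setminus\{0\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $d=2$ and let $\xi\cdot b$ be constant, $\xi\neq0$. For $l\ne0$ the vector
$a_l$ is orthogonal to both $\xi$ and $l$, so it vanishes unless $l$ is parallel to
$\xi$. The degenerate planar fields are therefore the shear flows
$a_0+U(\xi\cdot x)\xi^\perp$. For $d=3$, an ABC flow is nondegenerate as soon as
two of its three parameters are nonzero. The field
$(1,\sqrt2,0)\times\nabla(\cos x_1+\cos x_2+\cos x_3)$ is degenerate but satisfies
the condition in (iii). It mixes, but not exponentially in the sense of \eqref{as}.
\end{remark}

Let $t_{\rm mix}(\kappa)$ be the infimum of the times $t$ such that, with $\nu=0$,
we have $\E|\langle S_tu_0,g\rangle|^2\le1/4$ for all unit vectors
$u_0,g\in L^2_0$. The next statement shows that the dependence on $\kappa$ in
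\eqref{gap} cannot be improved in general.

\begin{corollary}\label{time}
If $b$ is nondegenerate, then
$c\kappa\le t_{\rm mix}(\kappa)\le C(\kappa+\kappa^{-1})$ for all $\kappa>0$. If
also $b\cdot\nabla\Psi=0$ for some nonzero real $\Psi\in H^1$, then
\[
c(\kappa+\kappa^{-1})\le t_{\rm mix}(\kappa)\le C(\kappa+\kappa^{-1}).
\]
This holds in particular for every planar field of zero mean that is not a shear
flow.
\end{corollary}

The theorem will follow from an estimate for smooth approximations of $b$. Let
$b_n=\sum_l\theta_l^na_le_l$ be the product de la Vall\'ee Poussin means of $b$.
They are real, divergence-free trigonometric polynomials, with
$0\le\theta^n_l\le1$ and $\theta^n_l=1$ for $|l|_\infty\le n$. They converge to $b$
in $L^2$, and $\|b_n\|_\infty\le3^d\|b\|_\infty$ if $b$ is bounded. Let $\Phi^n_t$
be the volume-preserving smooth flow of
\[
dX_t=b_n(X_t)\,dt+\sqrt{2\kappa}\,dB_t+\sqrt{2\nu}\,dB'_t,
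\]
where $B'$ is an independent Brownian motion. The solution of \eqref{STE} with
drift $b_n$ is
\begin{equation}\label{un}
u^n_t=\E\bigl[u_0\circ(\Phi^n_t)^{-1}\,\big|\,B\bigr];
\end{equation}
see \cite{Ku}. For smooth $u_0$, It\^o's formula shows that
\begin{equation}\label{corr}
f(t,x,z)=\E\bigl[u^n_t(x+z)\,\overline{u^n_t(x)}\bigr]
\end{equation}
is a smooth solution of the \emph{two-point equation}
\begin{equation}\label{two}
\partial_tf+b_n(x)\cdot\nabla_xf+\bigl(b_n(x+z)-b_n(x)\bigr)\cdot\nabla_zf
=\kappa\Delta_xf+\nu\bigl((\nabla_x-\nabla_z)^2+\Delta_z\bigr)f .
\end{equation}
We write $f=\sum_kf_k(t,z)e_k(x)$. Thus $f_0$ is the average of $f$ over $x$,
while $f(0)$ is the initial value. For $z\in\T^d$, $|z|$ is the distance to the
origin.

\begin{proposition}\label{mainprop}
Consider either of the following cases.
\begin{enumerate}
\item[\rm(a)] $b$ is nondegenerate, and $R(h)=|\int_{\T^d}h\,dz|$.
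\item[\rm(b)] $b$ is not an iterated shear, and $R(h)=\|h\mathbf 1_{\{|z|>r\}}\|$
for a sufficiently small $r=r(b)>0$.
\end{enumerate}
There are constants $c\in(0,1]$, $C$ and $n_0$ such that, for $n\ge n_0$,
$\kappa>0$ and $\nu\in[0,1]$, every smooth solution of \eqref{two} satisfies
\[
\|f(t)\|^2\le2e^{-2\lambda t}\|f(0)\|^2+C\sup_{s\le t}R(f_0(s))^2,
\qquad\lambda=\frac{c\,\kappa}{(1+\kappa)^2}.
\]
\end{proposition}

Case (a) gives Theorem~\ref{main}(i). Case (b) is used in Section~\ref{sec3}.

To prepare the proof, introduce the complex vector fields
\[
V_l=(e^{il\cdot z}-1)\,a_l\cdot\nabla_z,\qquad l\in\Z^d .
\]
They are divergence-free because $a_l\cdot l=0$. Hence $V_l^*=-V_{-l}$. Also
$V_0=0$. Since $a_l\cdot(k-l)=a_l\cdot k$, equation \eqref{two} becomes
\begin{equation}\label{modes}
\partial_tf_k=-\sum_l\theta^n_l\,(V_l+i\,a_l\cdot k)f_{k-l}
-(\kappa+\nu)|k|^2f_k+2\nu(\Delta-ik\cdot\nabla)f_k .
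\end{equation}
The first order part of \eqref{two} is a divergence-free field on $\T^{2d}$.
Therefore
\begin{equation}\label{energy}
\frac d{dt}\|f\|^2\le-2\kappa D_1^2-2D_2^2,\qquad
D_1^2:=\sum_k|k|^2\|f_k\|^2,\quad D_2^2:=\nu\sum_k\|\nabla f_k\|^2 .
\end{equation}
When $\nu=0$, the right side does not involve $f_0$. We shall recover $f_0$ from the
term $V_kf_0$ in \eqref{modes}, using finitely many values of $k$.

For a finite set $F=-F\subset\Z^d\setminus\{0\}$ and smooth $h$, put
\[
K=\sum_{k\in F}V_k^*V_k-\nu\Delta,\qquad
\cE(h)=\langle Kh,h\rangle=\sum_{k\in F}\|V_kh\|^2+\nu\|\nabla h\|^2 .
\]
We establish three properties of $K$ in turn. For $F$ large, $\cE$ controls all the
fields $V_l$, and it satisfies a Poincar\'e inequality. Finally, $K$ controls
second derivatives along the fields.

The first lemma is the reason why no derivative of $b$ is needed.

\begin{lemma}\label{dom}
For every sufficiently large $F$ and all smooth $h$,
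\begin{equation}\label{domeq}
\sum_{l\ne0}|l|^{-2}\|V_lh\|^2\le C\,\cE(h).
\end{equation}
\end{lemma}

\begin{proof}
Since $\sum_l|a_l|^2<\infty$, it suffices to find $F$ and $C$ such that
\begin{equation}\label{point}
|e^{il\cdot z}-1|\,|a_l\cdot\zeta|\le C|l|\,|a_l|\sum_{k\in F}
|e^{ik\cdot z}-1|\,|a_k\cdot\zeta|
\end{equation}
for all $l\ne0$, $z\in\T^d$ and $\zeta\in\mathbb C^d$. By compactness we need only
do this for $z=z_0+y$, with $z_0$ fixed and $y$ small.

Let $\Lambda_0$ be the set of $l\ne0$ with $e^{il\cdot z_0}=1$, and let $\Lambda_1$
be the set of the other $l\neq0$. Choose a finite $F_1\subset\Lambda_1$ such that
$(a_k)_{k\in F_1}$ is a basis of the complex span of $(a_l)_{l\in\Lambda_1}$.
Choose a finite $F_0\subset\Lambda_0$ such that the matrices
$(a_k\otimes k)_{k\in F_0}$ form a basis of the complex span of
$(a_l\otimes l)_{l\in\Lambda_0}$. For small $y$,
\[
|e^{ik\cdot z}-1|\ge c\quad(k\in F_1),\qquad
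|e^{ik\cdot z}-1|\ge\tfrac12|k\cdot y|\quad(k\in F_0).
\]
If $l\in\Lambda_1$, the left side of \eqref{point} is at most
$2|a_l\cdot\zeta|\le C|a_l|\sum_{k\in F_1}|a_k\cdot\zeta|$. If $l\in\Lambda_0$, it
is at most
\[
|l\cdot y|\,|a_l\cdot\zeta|\le C|l|\,|a_l|\sum_{k\in F_0}|k\cdot y|\,|a_k\cdot\zeta| ,
\]
because the coordinates of $a_l\otimes l$ in the chosen basis are bounded by
$C|l||a_l|$. This proves \eqref{point} near $z_0$ whenever $F\supset F_0\cup F_1$.
\end{proof}

The geometric hypotheses of Proposition~\ref{mainprop} enter only through the next
lemma.

\begin{lemma}\label{poincare}
In both cases of Proposition~\ref{mainprop}, for every sufficiently large $F$ and
all smooth $h$,
\begin{equation}\label{poineq}
\|h\|\le C\bigl(\cE(h)^{1/2}+R(h)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
(a) We may assume that $h$ has zero mean. Since $a_k\cdot k=0$,
\begin{equation}\label{Vhat}
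\widehat{V_kh}(\xi)=i(a_k\cdot\xi)\bigl(\hat h(\xi-k)-\hat h(\xi)\bigr).
\end{equation}
Nondegeneracy means that no real $\xi\ne0$ satisfies $a_k\cdot\xi=0$ for all
$k\ne0$. So there are $F$ and $\delta>0$ such that the sets
\[
\Gamma_k=\{\xi\in\Z^d\setminus\{0\}:|a_k\cdot\xi|\ge\delta|\xi|\},\qquad k\in F,
\]
cover $\Z^d\setminus\{0\}$. On a line $\ell=\xi_0+\Z k$, the function
$|a_k\cdot\xi|$ has a constant value $\rho$. If $\ell$ meets $\Gamma_k$, then
$\rho\ge\delta$, and $\ell\cap\Gamma_k$ lies in the ball of radius $\rho/\delta$.
It thus has at most $1+2\rho/\delta\le3\rho/\delta$ points. By telescoping,
\[
\sup_\ell|\hat h|^2\le2\Bigl(\sum_{\xi\in\ell}|\hat h(\xi)|^2\Bigr)^{1/2}
\Bigl(\sum_{\xi\in\ell}|\hat h(\xi-k)-\hat h(\xi)|^2\Bigr)^{1/2}.
\]
Multiply by $3\rho/\delta$ and sum over the lines. By \eqref{Vhat} and the
Cauchy--Schwarz inequality,
\[
\sum_{\xi\in\Gamma_k}|\hat h(\xi)|^2\le\frac6\delta\,\|h\|\,\|V_kh\| .
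\]
Summing over $k\in F$ gives \eqref{poineq}.

(b) Define subspaces of $\R^d$ by $\cN_0=\{0\}$ and
\[
\cN_{j+1}=\{\xi\in\R^d:a_k\cdot\xi=0\text{ for all }k\in\Z^d\setminus\cN_j\}.
\]
By induction they increase, so they stabilize at a subspace $\cN$. For
$\xi\in\cN_{j+1}$, the function $\xi\cdot b$ has its Fourier support in $\cN_j$,
and so is invariant under translations orthogonal to $\cN_j$. If $\cN=\R^d$, an
orthonormal basis adapted to the subspaces $\cN_j$ would exhibit $b$ as an iterated
shear. Hence $\cN\ne\R^d$.

Now $\cN$ is the common kernel of the forms $\xi\mapsto a_k\cdot\xi$ with
$k\notin\cN$. There are therefore a finite set $F'\subset\Z^d\setminus\cN$ and
$\delta>0$ such that the sets
\[
\Gamma_k=\{\xi\in\R^d:|a_k\cdot\xi|\ge\delta\dist(\xi,\cN)\},\qquad k\in F',
\]
cover $\R^d$. On a line $\tau\mapsto\xi_0+\tau k$ we again have
$|a_k\cdot\xi|\equiv\rho$. The parameters $\tau$ of the points in $\Gamma_k$ form an
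interval of length at most $2\rho/(\delta\dist(k,\cN))$. Let $G$ be the Fourier
transform of $g\in C_c^\infty(\R^d)$. On each line
$\sup|G|^2\le2\int|G||k\cdot\nabla G|\,d\tau$, and integration over the lines gives
\[
\int_{\Gamma_k}|G|^2\,d\xi\le C\|G\|_{L^2(\R^d)}
\|(a_k\cdot\xi)\,k\cdot\nabla G\|_{L^2(\R^d)} .
\]
By Plancherel's theorem and $a_k\cdot k=0$,
\[
\|g\|_{L^2(\R^d)}\le C\sum_{k\in F'}\|(k\cdot z)\,a_k\cdot\nabla g\|_{L^2(\R^d)} .
\]
Choose $r<1$ so that $|k\cdot z|\le2|e^{ik\cdot z}-1|$ for $k\in F'$ and
$|z|\le2r$. Take $g=\chi h$, where $\chi$ is smooth, equals one for $|z|\le r$ and
vanishes for $|z|\ge2r$. If $F\supset F'$ we obtain
$\|\chi h\|\le C(\cE(h)^{1/2}+R(h))$. Since $\|(1-\chi)h\|\le CR(h)$, this proves
\eqref{poineq}.
\end{proof}

From now on $F$ is fixed so that Lemmas~\ref{dom} and~\ref{poincare} hold. The
fields $V_k$ all vanish at $z=0$, and H\"ormander's condition can fail on larger
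sets. Near each point, however, they are multiples of \emph{affine} fields, and
affine fields generate a finite-dimensional Lie group. The following lemma is a
case of a known regularity property of unitary representations (cf.\ \cite{ER}). We
give the proof in order to follow the dependence on $\nu$.

\begin{lemma}\label{affine}
Let $Y_i=(L_iz+c_i)\cdot\nabla$, $1\le i\le m$, be real affine vector fields on
$\R^d$ with $\operatorname{tr}L_i=0$, and let $Y_{m+j}=\sqrt\nu\,\partial_j$,
$1\le j\le d$. There is $C$, independent of $\nu\ge0$, such that in $L^2(\R^d)$
\[
\sum_{i,j}\|Y_iY_jw\|\le C\Bigl(\Bigl\|\sum_iY_i^2w\Bigr\|+\|w\|\Bigr),
\qquad w\in C_c^\infty(\R^d).
\]
\end{lemma}

\begin{proof}
Let $\mathbf e_j$ be the standard basis of $\R^d$. Define linear maps of
$\R^d\times\R^2$ by
\[
M_i(z,s_1,s_2)=(L_iz+s_1c_i,0,0),\qquad M_{m+j}(z,s_1,s_2)=(s_2\mathbf e_j,0,0).
\]
Let $\mathcal G$ be the connected Lie subgroup of $GL_{d+2}(\R)$ whose Lie algebra
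they generate, with its own manifold structure. The right-invariant fields
\[
X_iW(g)=\frac d{dt}W(e^{tM_i}g)\Big|_{t=0}
\]
satisfy H\"ormander's condition on $\mathcal G$. None of these objects depends on
$\nu$.

The group preserves the plane $\R^d\times\{(1,\sqrt\nu)\}$, which we identify with
$\R^d$, and acts on it by volume-preserving affine maps. For $W_z(g)=w(gz)$ we have
$X_iW_z(g)=(Y_iw)(gz)$. Theorem~\ref{RS} in the Appendix, applied to $W_z$ near the
identity, gives
\[
\sum_{i,j}\int_U|(Y_iY_jw)(gz)|^2\,dg\le
C\int_{U'}\Bigl(\Bigl|\sum_i(Y_i^2w)(gz)\Bigr|^2+|w(gz)|^2\Bigr)dg .
\]
Integrate over $z\in\R^d$. Each $g$ preserves volume, so the lemma follows from
Fubini's theorem.
\end{proof}

Let $\cD$ be the closure of $C^\infty(\T^d)$ in the norm
$(\|h\|^2+\cE(h))^{1/2}$. The estimates \eqref{domeq} and \eqref{poineq} extend to
$h\in\cD$.

\begin{lemma}\label{second}
The operator $K$ is essentially self-adjoint on $C^\infty(\T^d)$. If $w$ belongs to
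the domain of its closure and $k\in F$, then $V_kw\in\cD$ and
\begin{equation}\label{secondeq}
\cE(V_kw)^{1/2}\le C\|(1+K)w\| ,
\end{equation}
with $C$ independent of $\nu\in[0,1]$.
\end{lemma}

\begin{proof}
The field $V_{-k}$ is the complex conjugate of $V_k$, and $F=-F$. Hence
\[
-K=\sum_{k\in F}\bigl((\re V_k)^2+(\im V_k)^2\bigr)+\nu\Delta
\]
is a sum of squares of smooth, real, divergence-free fields. The associated
Stratonovich flow is smooth and preserves volume \cite{Ku}. Its Markov semigroup is
therefore a strongly continuous contraction semigroup on $L^2$ that leaves
$C^\infty$ invariant. So $C^\infty$ is a core for the generator, and
$(1+K)C^\infty$ is dense. This proves essential self-adjointness. It is now enough
to prove \eqref{secondeq} for smooth $w$.

Fix $z_0$ and work in Euclidean coordinates near it. For $k\in F$ put
\[
A_k=\begin{cases}
(e^{ik\cdot z_0}-1)\,a_k\cdot\nabla,& e^{ik\cdot z_0}\ne1,\\
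i\,k\cdot(z-z_0)\;a_k\cdot\nabla,& e^{ik\cdot z_0}=1.
\end{cases}
\]
Then $V_k=\gamma_kA_k$, where $\gamma_k$ is a smooth function of $k\cdot z$ and
$\gamma_k(z_0)=1$. Functions of $k\cdot z$ commute with $A_k$ and $A_k^*$. Thus
\[
K=K^{z_0}+\sum_{k\in F}(|\gamma_k|^2-1)A_k^*A_k,\qquad
K^{z_0}:=\sum_{k\in F}A_k^*A_k-\nu\Delta=-\sum_iY_i^2,
\]
where the $Y_i$ are the fields $\re A_k$, $\im A_k$ and $\sqrt\nu\,\partial_j$.

Let $w$ be supported in the ball of radius $\eta$ about $z_0$, and put
$Q(w)=\sum_{i,j}\|Y_iY_jw\|$. Lemma~\ref{affine} gives
\[
Q(w)\le C(\|Kw\|+\|w\|)+C\eta\,Q(w).
\]
For small $\eta$, independent of $\nu$, the last term is absorbed. Also
$\sum_i\|Y_iw\|^2\le Q(w)\|w\|$. The functions $V_lV_kw$, $l\in F$, and
$\sqrt\nu\,\partial_jV_kw$ are combinations of the $Y_iY_jw$ and the $Y_iw$, with
coefficients bounded uniformly in $\nu\le1$. Hence
$\cE(V_kw)^{1/2}\le C(\|Kw\|+\|w\|)$ for such $w$.

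Finally, take a finite partition of unity $(\chi_\alpha)$ subordinate to these
balls. For any smooth $w$,
\[
\|K(\chi_\alpha w)\|+\|\chi_\alpha w\|\le
C\bigl(\|Kw\|+\cE(w)^{1/2}+\|w\|\bigr)\le C\|(1+K)w\| .
\]
Summing the local estimates for $\chi_\alpha w$ proves \eqref{secondeq}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mainprop}]
Choose $n_0$ so that $\theta^n_k=1$ for $k\in F$ and $n\ge n_0$. Put
\[
w=(1+K)^{-1}f_0,\qquad J=\re\sum_{k\in F}\langle f_k,V_kw\rangle,\qquad
M^2=\langle f_0,Kw\rangle=\cE(w)+\|Kw\|^2 .
\]
We have $\cE(w)\le\|f_0\|^2$, so $|J|\le\|f\|^2$. By Lemma~\ref{second},
\begin{equation}\label{wbound}
\|V_kw\|+\cE(V_kw)^{1/2}\le C\|f_0\|,\qquad k\in F .
\end{equation}
Apply Lemma~\ref{poincare} to $w$. Since $f_0=w+Kw$ and $R(w)\le R(f_0)+\|Kw\|$,
there is $C_1\ge1$ with
\begin{equation}\label{coercive}
\|f_0\|^2\le C_1\bigl(M^2+R(f_0)^2\bigr).
\end{equation}

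We differentiate $J$, and begin with the terms $\langle\partial_tf_k,V_kw\rangle$.
The term $l=k$ in \eqref{modes} is $-V_kf_0$. Its contribution is
\[
-\re\sum_{k\in F}\langle V_kf_0,V_kw\rangle
=-M^2+\nu\re\langle\nabla f_0,\nabla w\rangle\le-M^2+D_2\|f_0\| .
\]
For $l\ne k$ we have $|l|\le(1+|k|)|k-l|$. Integrating by parts and using
\eqref{domeq} and \eqref{wbound}, we find
\begin{align*}
\sum_{l\ne0,k}|\langle V_lf_{k-l},V_kw\rangle|
&\le\Bigl(\sum_{l\ne0,k}|l|^2\|f_{k-l}\|^2\Bigr)^{1/2}
\Bigl(\sum_{l\ne0}|l|^{-2}\|V_{-l}V_kw\|^2\Bigr)^{1/2}\\
&\le CD_1\|f_0\| .
\end{align*}
The other terms of \eqref{modes} satisfy
\begin{align*}
\sum_{l\ne k}|a_l\cdot k|\,|\langle f_{k-l},V_kw\rangle|
+(\kappa+\nu)|k|^2|\langle f_k,V_kw\rangle|&\le C(1+\kappa)D_1\|f_0\|,\\
\nu|\langle\nabla f_k,\nabla V_kw\rangle|+\nu|\langle k\cdot\nabla f_k,V_kw\rangle|
&\le CD_2\|f_0\| .
\end{align*}

The part of $J'$ in which $w$ is differentiated equals
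$\re\langle q,\partial_tf_0\rangle$, where
\[
q=(1+K)^{-1}\sum_{k\in F}V_k^*f_k .
\]
From $\|q\|^2+\cE(q)=\sum_{k\in F}\langle f_k,V_kq\rangle\le D_1\cE(q)^{1/2}$ we get
$\cE(q)\le D_1^2$. By \eqref{modes},
$\partial_tf_0=-\sum_l\theta^n_lV_lf_{-l}+2\nu\Delta f_0$. Another use of
\eqref{domeq} gives
\[
|\langle q,\partial_tf_0\rangle|\le
D_1\Bigl(\sum_{l\ne0}|l|^{-2}\|V_{-l}q\|^2\Bigr)^{1/2}+2D_2\,\cE(q)^{1/2}
\le C(D_1^2+D_2^2).
\]

We collect these bounds and apply \eqref{coercive} and Young's inequality. There is
$C_2\ge1$ such that
\[
J'\le-\frac1{2C_1}\|f_0\|^2+R(f_0)^2+C_2\bigl((1+\kappa)^2D_1^2+D_2^2\bigr).
\]
Set
\[
\varepsilon=\frac{\kappa}{C_2(1+\kappa)^2}\le\min\Bigl(\kappa,\frac14\Bigr),
\qquad H=\|f\|^2+\varepsilon J .
\]
Then $\frac34\|f\|^2\le H\le\frac54\|f\|^2$. By \eqref{energy} and the inequality
$\|f\|^2\le\|f_0\|^2+D_1^2$,
\[
H'\le-\kappa D_1^2-\frac{\varepsilon}{2C_1}\|f_0\|^2+\varepsilon R(f_0)^2
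\le-\frac{\varepsilon}{4C_1}H+\varepsilon R(f_0)^2 .
\]
Gr\"onwall's lemma gives the proposition with $\lambda=\varepsilon/(8C_1)$.
\end{proof}

We can now prove the main theorem and its corollary.

\begin{proof}[Proof of Theorem~\ref{main}]
We first record a pathwise bound. By \eqref{ito} and It\^o's formula, the process
$\hat u_t(m)\exp(im\cdot(a_0t+\sqrt{2\kappa}B_t))$ is absolutely continuous. Its
derivative has modulus
$|i\langle m\cdot(b-a_0)u_t,e_m\rangle+\nu|m|^2\hat u_t(m)|$. Hence, almost surely,
\begin{equation}\label{lip}
\bigl||\hat u_t(m)|-|\hat u_s(m)|\bigr|\le
\bigl(\|m\cdot(b-a_0)\|+\nu|m|^2\bigr)\|u_0\|\,|t-s| .
\end{equation}

(i) Let $u_0$ be smooth with zero mean, and define $f$ by \eqref{corr}. Then
$\|f(0)\|=\|u_0\|^2$ and $\int f_0\,dz=\E|\int u^n_t\,dx|^2=0$.
Proposition~\ref{mainprop}(a) gives
\[
\E|\langle u^n_t,g\rangle|^2=\iint f(t,x,z)\,\overline{g(x+z)}\,g(x)\,dx\,dz
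\le\|f(t)\|\,\|g\|^2\le2e^{-\lambda t}\|u_0\|^2\|g\|^2 .
\]
By Lemma~\ref{wp}, $\langle u^n_t,g\rangle$ converges weakly in $L^2(\Omega)$ to
$\langle S_tu_0,g\rangle$. So \eqref{gap} holds for smooth $u_0$, and by density for
all $u_0\in L^2_0$.

To pass to an almost sure bound we sum over Fourier modes, in the spirit of
\cite{DKK,BBP1}. For $\xi,\eta\in\Z^d\setminus\{0\}$ let
$y_{\xi\eta}(t)=|\langle S_te_\xi,e_\eta\rangle|\le1$. By \eqref{lip} this function
is Lipschitz with constant $C|\eta|^2$. Therefore
\[
y_{\xi\eta}(t)^2\le\int_t^{t+1}\bigl(y_{\xi\eta}^2+|(y_{\xi\eta}^2)'|\bigr)d\tau
\le C|\eta|^2e^{-\lambda t/4}\int_0^\infty e^{\lambda\tau/4}y_{\xi\eta}(\tau)\,d\tau .
\]
By \eqref{gap}, the last integral has expectation at most $C/\lambda$. With
$\sigma=(d+3)/2$ it follows that
\[
\|S_t\|_{H^\sigma\to H^{-\sigma}}^2\le\sum_{\xi,\eta}|\xi|^{-2\sigma}|\eta|^{-2\sigma}
y_{\xi\eta}(t)^2\le\Theta_0e^{-\lambda t/4}\quad\text{for all }t,
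\qquad\E\Theta_0\le C/\lambda .
\]
Interpolation with $\|S_t\|_{L^2\to L^2}\le1$ gives \eqref{as} with
$\Theta=(1+\Theta_0)^{1/2}$.

(ii) Let $\xi$ be a unit vector with $\xi\cdot(b-a_0)=0$. By Dirichlet's theorem,
for each integer $Q>\sqrt d$ there are an integer $1\le j\le Q^d$ and $m\in\Z^d$
with $|j\xi-m|\le\sqrt d/Q$. Then $0<|m|\le2Q^d$ and
$\|m\cdot(b-a_0)\|\le\sqrt d\,\|b\|/Q$. Given $t\ge1$, take
$Q=\lceil2\sqrt d\,(1+\|b\|)t\rceil$. By \eqref{lip},
$|\langle S_te_m,e_m\rangle|\ge1/2$. Hence
$\|S_t\|_{H^s\to H^{-s}}\ge\frac12|m|^{-2s}\ge c_st^{-2ds}$.

(iii) If $m\cdot b$ is constant for some integer vector $m\ne0$, then
$|\langle S_te_m,e_m\rangle|\equiv1$ by \eqref{lip}.

Suppose that there is no such $m$. Since the $S_t$ are contractions, it suffices to
prove that $\E|\hat u_t(\xi)|^2\to0$ for smooth $u_0$ and each
$\xi\in\Z^d\setminus\{0\}$. Choose $k\ne0$ with $a_k\cdot\xi\ne0$, and let
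$n\ge|k|_\infty$. For $f$ as in \eqref{corr} put
\[
p_t(\eta)=\langle f_0(t),e_\eta\rangle=\E|\hat u^n_t(\eta)|^2 .
\]
Note that $\|V_le_\eta\|\le2|a_l||\eta|$. From \eqref{modes} and \eqref{Vhat} we
obtain
\[
|\partial_tp_t(\eta)|\le C'D_1,\qquad
\bigl|\partial_t\langle f_k,e_\eta\rangle
+i(a_k\cdot\eta)\bigl(p_t(\eta-k)-p_t(\eta)\bigr)\bigr|\le C'D_1 .
\]
Here $C'$ may depend on $k$, $\eta$ and $\kappa$, but not on $n$ or $t$. Integrate
the second relation against a fixed smooth bump function translated to $(t,t+1)$.
Integrating by parts, and using the first relation and $\|f_k\|\le D_1$, we get
\[
|a_k\cdot\eta|\,|p_t(\eta-k)-p_t(\eta)|\le C'\int_t^{t+1}D_1\,d\tau
\le C'\bigl(\|f(t)\|^2-\|f(t+1)\|^2\bigr)^{1/2}.
\]
The last step uses \eqref{energy}. Apply this at the points $\eta=\xi-jk$,
$0\le j<L$, where $a_k\cdot\eta=a_k\cdot\xi$. As $\sum_\eta p_t(\eta)\le\|u_0\|^2$,
\[
p_t(\xi)\le\|u_0\|^2/L+C'_L\bigl(\|f(t)\|^2-\|f(t+1)\|^2\bigr)^{1/2}.
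\]
By Helly's theorem, along a subsequence of $n$ the nonincreasing functions
$\|f(t)\|^2$ converge everywhere to a nonincreasing function $\varphi\ge0$. Weak
lower semicontinuity yields
\[
\E|\hat u_t(\xi)|^2\le\|u_0\|^2/L+C'_L\bigl(\varphi(t)-\varphi(t+1)\bigr)^{1/2}.
\]
Let $t\to\infty$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{time}]
The upper bound follows from \eqref{gap}. For the first lower bound take $u_0=e_m$
with $|m|=1$, and put
\[
v_t(x)=\E\bigl[u^n_t(x)\exp\bigl(-im\cdot(x-a_0t-\sqrt{2\kappa}B_t)\bigr)\bigr].
\]
Then $v_0=1$ and
$\partial_tv+b_n\cdot\nabla v+im\cdot(b_n-a_0)v=\kappa\Delta v$. The energy identity
gives $2\kappa\int_0^\infty\|\nabla v\|^2dt\le1$. Since $b_n-a_0$ has zero mean,
$|\frac d{dt}\int v\,dx|\le\|b\|\,\|\nabla v\|$. Hence
\[
\bigl|\E\bigl[\hat u^n_t(m)\,e^{im\cdot(a_0t+\sqrt{2\kappa}B_t)}\bigr]-1\bigr|
\le\|b\|\sqrt{t/(2\kappa)} .
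\]
This passes to the weak limit. So $\E|\hat u_t(m)|>1/2$ for
$t<\kappa/(2\|b\|^2)$, and $t_{\rm mix}\ge\kappa/(2\|b\|^2)$.

Given $\Psi$, let $\psi$ be $\arctan\Psi$, centred and normalized in $L^2$. Then
$\psi\in H^1\cap L^\infty$ and $b\cdot\nabla\psi=0$. The function
$v_t=\E S_t\psi$ satisfies \eqref{parab} and \eqref{paraben} below with $h=0$.
Testing against $\psi$ gives
\[
\E\langle S_t\psi,\psi\rangle=1-\kappa\int_0^t\langle\nabla v,\nabla\psi\rangle\,d\tau
\ge1-\|\nabla\psi\|\sqrt{\kappa t/2}.
\]
Thus $t_{\rm mix}\ge1/(2\kappa\|\nabla\psi\|^2)$. For a planar field of zero mean
we may take $\Psi$ to be the stream function.
\end{proof}

\section{Application to the Sobolev stochastic flow}\label{sec3}

In this section $b$ is bounded, measurable and divergence-free, and we also view it
as a periodic field on $\R^d$. Let $\phi^n_t$ be the flow of \eqref{SDE} with drift
$b_n$. We use the following results of \cite{MNP}.
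\begin{enumerate}
\item[(F1)] Equation \eqref{SDE} generates a cocycle $\phi_t$ of homeomorphisms of
$\R^d$ over the Wiener shift $\vartheta$. Moreover
$\phi_t\in L^2(\Omega;W^{1,p}(U))$ for all $1<p<\infty$ and all bounded open sets
$U$ \cite[Theorem~3, Corollary~5, Proposition~6]{MNP}.
\item[(F2)] There is $C_d$, depending only on $d$, such that with
$\beta=C_d\|b\|_\infty^2/\kappa$,
\[
\E|\phi_t(x)-\phi_t(y)|^2\le C_de^{\beta t}|x-y|^2 .
\]
The same bound holds for every $\phi^n_t$ \cite[Proposition~7, Corollary~14]{MNP}.
\item[(F3)] For each $t$ and $x$, $\phi^n_t(x)\to\phi_t(x)$ in probability
\cite[Theorem~13]{MNP}.
\end{enumerate}
These are stated in \cite{MNP} for unit noise, and the estimates are proved on a
unit time interval. The form (F2) follows by Brownian scaling, with time unit
$2\kappa/\|b\|_\infty^2$, and the Markov property. For (F3) one cuts $b_n$ off
outside a ball of radius $n$ and passes to subsequences that converge almost
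everywhere.

By uniqueness, $\phi_t$ descends to the torus. By (F3) it preserves volume, and
$S_tu_0=u_0\circ\phi_t^{-1}$ when $\nu=0$. A map in $W^{1,p}$ with $p>d$ is
differentiable almost everywhere. Since volume is preserved, the chain rule holds
almost everywhere. So $\nabla\phi_N$, $N\in\mathbb N$, is a matrix cocycle over the
measure-preserving map
\[
(\omega,x)\longmapsto(\vartheta_1\omega,\phi_1(x,\omega))
\]
of the product of one-sided Wiener space and $\T^d$. By Girsanov's theorem, the law
of $\phi_1(x)$ on $\T^d$ is equivalent to Lebesgue measure. Hence this map is ergodic
\cite[Chapter~I]{Ki}. By (F1), $\log^+|\nabla\phi_1|$ is integrable. The
Furstenberg--Kesten theorem now shows that the \emph{top Lyapunov exponent}
\[
\lambda_1=\lim_{N\to\infty}\frac1N\log|\nabla\phi_N(x,\omega)|
\]
exists and is the same for almost every $(\omega,x)$.

\begin{theorem}\label{lyap}
Let $b$ be bounded, measurable and divergence-free. If $b$ is an iterated shear,
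then $\lambda_1=0$ for every $\kappa>0$. Otherwise
\[
\frac{c\,\kappa}{(1+\kappa)^2}\le\lambda_1\le\frac{C_d\|b\|_\infty^2}{\kappa}
\qquad\text{for every }\kappa>0 .
\]
\end{theorem}

The two bounds have the same order for large $\kappa$. We do not claim that the
lower bound is sharp for small $\kappa$.

\begin{proof}
(1) \emph{Iterated shears.} If $b$ is an iterated shear, so is each convolution
$b_n$, in the same coordinates. Hence $\nabla\phi^n_1-I$ is strictly lower
triangular. By (F3) and bounded convergence, a subsequence of $\phi^n_1$ converges
almost surely to $\phi_1$ in $L^1_{\rm loc}$. So $\nabla\phi_1-I$ is strictly lower
triangular as well.

Thus $\nabla\phi_N=(I+T_N)\cdots(I+T_1)$, where $(T_j)$ is a stationary sequence of
strictly lower triangular matrices. In particular $|\nabla\phi_N|\ge1$. Any product
of $d$ of the $T_j$ vanishes, so
\[
|\nabla\phi_N|\le(N+1)^d\Bigl(1+\max_{j\le N}|T_j|\Bigr)^d .
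\]
Since $\log(1+|T_1|)$ is integrable, $\max_{j\le N}\log(1+|T_j|)=o(N)$ almost
surely. Therefore $\lambda_1=0$.

(2) \emph{The upper bound.} By (F2) and Fatou's lemma,
$\E\int_{\T^d}|\nabla\phi_N|^2dx\le Ce^{\beta N}$. Hence $\lambda_1\le\beta/2$.

(3) \emph{The lower bound.} Suppose that $b$ is not an iterated shear. Fix a
nonzero smooth function $0\le\chi\le1$ supported in the unit ball of $\R^d$. Let $x$
be uniformly distributed on $\T^d$ and let $v$ have density proportional to $\chi$,
with $x$, $v$ and $B$ independent. For $0<\varepsilon<1$ put
\[
Z^{n,\varepsilon}_t=\phi^n_t(x+\varepsilon v)-\phi^n_t(x)\in\R^d .
\]
Let $f(0,x,z)=\chi(z/\varepsilon)$. Let $f(t)$ be the expectation of the function
obtained by transporting $f(0)$ along the volume-preserving flow
\[
(x,z)\longmapsto\bigl(\phi^n_t(x),\ \phi^n_t(x+z)-\phi^n_t(x)\bigr)
\]
of $\T^{2d}$. Then $f$ is a smooth solution of \eqref{two} with $\nu=0$, and
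$0\le f\le1$. Its integral $\mu_\varepsilon$ is a constant multiple of
$\varepsilon^d$. The function $f(t)/\mu_\varepsilon$ is the density of
$(\phi^n_t(x),Z^{n,\varepsilon}_t)$ on $\T^{2d}$.

We have $\|f(0)\|^2\le\mu_\varepsilon$. With $R$ as in case (b) of
Proposition~\ref{mainprop}, the estimate (F2) gives, for $s\le t$,
\[
R(f_0(s))^2\le\iint_{\{|z|>r\}}f(s)\,dx\,dz\le
\mu_\varepsilon\,\PP(|Z^{n,\varepsilon}_s|>r)\le C\mu_\varepsilon e^{\beta t}\varepsilon^2 .
\]
The proposition yields
$\|f(t)\|^2\le C\mu_\varepsilon(e^{-2\lambda t}+e^{\beta t}\varepsilon^2)$. By the
Cauchy--Schwarz inequality, for every $L>0$,
\[
\PP(|Z^{n,\varepsilon}_t|<\varepsilon L)\le
C\mu_\varepsilon^{-1}(\varepsilon L)^{d/2}\|f(t)\|
\le CL^{d/2}\bigl(e^{-2\lambda t}+e^{\beta t}\varepsilon^2\bigr)^{1/2}.
\]
Let $n\to\infty$, using (F3). Then let $\varepsilon\to0$, using the almost
everywhere differentiability of $\phi_t$. The ball of radius $L$ is open, so the
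bound survives both limits:
\[
\PP(|\nabla\phi_t(x)v|<L)\le CL^{d/2}e^{-\lambda t}.
\]
Take $t=N$ and $L=e^{\gamma N}$ with $\gamma<2\lambda/d$. The right side tends to
zero as $N\to\infty$. As $|v|\le1$, we conclude that $\lambda_1\ge2\lambda/d$.
\end{proof}

Theorem~\ref{main} says that energy moves to high frequencies at least
exponentially fast, and (F2) says that it moves at most exponentially fast. As in
\cite{BBP2,BBP3}, the two bounds together determine the dissipation time and the
cumulative spectrum. Let $\Pi_N$ be the projection onto the frequencies $|m|\le N$.

\begin{corollary}\label{batchelor}
Let $b$ be bounded, measurable, divergence-free and nondegenerate. Fix $\kappa>0$
and a smooth $u_0\in L^2_0$ with $\|u_0\|=1$. There are $c,C>0$, depending on $b$,
$\kappa$ and $u_0$ but not on $\nu$, such that the following hold.
\begin{enumerate}
\item[\rm(i)] For $0<\nu\le1$ and $t\ge0$,
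$\E\|S_tu_0\|^2\le C\nu^{-d/2}e^{-\lambda t}$. For $0<\nu\le c$ and
$t\le c\log(1/\nu)$, $\E\|S_tu_0\|^2\ge1/2$.
\item[\rm(ii)] For $C\le N\le\nu^{-1/2}$,
\[
c\log N\le\int_0^\infty\E\|\Pi_NS_tu_0\|^2\,dt\le C\log N .
\]
\end{enumerate}
\end{corollary}

By the It\^o isometry, the integral in (ii) is the mean energy at frequencies up to
$N$ in the steady state of \eqref{STE} with an independent white-in-time source of
profile $u_0$. Thus (ii) is the cumulative form of Batchelor's law.

\begin{proof}
The bound \eqref{gap} holds for $S_tu_0$ and, by its proof, for $u^n_t$ with
$n\ge n_0$. Summing over the modes $|m|\le N$ gives, for either process,
\begin{equation}\label{low}
\E\|\Pi_Nu_t\|^2\le\min(1,CN^de^{-\lambda t}).
\end{equation}
This proves the upper bound in (ii). With $N=\nu^{-1/2}$ the energy identity gives
\[
\frac d{dt}\E\|u^n_t\|^2=-2\nu\,\E\|\nabla u^n_t\|^2
\le-2\,\E\|u^n_t\|^2+2\,\E\|\Pi_Nu^n_t\|^2 .
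\]
Since $\lambda\le1$, the upper bound in (i) follows from \eqref{low}, Gr\"onwall's
lemma and weak lower semicontinuity.

For fixed $t$, the map $(\Phi^n_t)^{-1}$ has the law of the flow with drift $-b_n$
and with $\kappa+\nu$ in place of $\kappa$. By \eqref{un} and (F2),
$\E\|\nabla u^n_t\|^2\le Ce^{\beta t}$. For $N\le\nu^{-1/2}$ we get
\[
\E\|\Pi_Nu^n_t\|^2\ge1-2\nu\int_0^t\E\|\nabla u^n_s\|^2ds
-N^{-2}\,\E\|\nabla u^n_t\|^2\ge1-CN^{-2}e^{(\beta+1)t}.
\]
Each coefficient $\hat u^n_t(m)=\E[\langle u_0,e_m\circ\Phi^n_t\rangle\,|\,B]$
converges strongly in $L^2(\Omega)$, by (F3). So the same lower bound holds for
$S_tu_0$. For large $N$ it is at least $1/2$ when $t\le c\log N$. This proves the
lower bounds in (i) and (ii).
\end{proof}

\section*{Appendix}

The proof of Lemma~\ref{affine} uses the following local estimate of Rothschild and
Stein \cite[Theorem~16]{RS}. See also \cite{BB} for a detailed account.

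\begin{theorem}\label{RS}
Let $X_1,\dots,X_m$ be smooth real vector fields on a manifold with a smooth
positive measure. Suppose that they and their iterated brackets span every tangent
space. Then every point has relatively compact neighbourhoods $U\subset U'$ such
that, for some $C$ and all smooth $W$,
\[
\sum_{i,j}\|X_iX_jW\|_{L^2(U)}^2\le
C\Bigl(\Bigl\|\sum_iX_i^2W\Bigr\|_{L^2(U')}^2+\|W\|_{L^2(U')}^2\Bigr).
\]
\end{theorem}

We also used the following well-posedness statement. The idea of reducing uniqueness
in the Brownian filtration to a parabolic equation comes from \cite{LR,Ma}.

\begin{lemma}\label{wp}
Let $b\in L^2$ be divergence-free and let $u_0\in L^\infty$. There is a unique weak
solution $u$ of \eqref{STE}, and almost surely $\|u_t\|\le\|u_0\|$ for all $t$. For
each $t$ and $g\in L^2$, $\langle u^n_t,g\rangle\to\langle u_t,g\rangle$ weakly in
$L^2(\Omega)$.
\end{lemma}

\begin{proof}
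Let $u$ be a weak solution and let $h:[0,T]\to\R^d$ be bounded, measurable and
deterministic. Put
\[
\mathcal M_t=\exp\Bigl(\int_0^th\cdot dB-\frac12\int_0^t|h|^2ds\Bigr),\qquad
v_t=\E[\mathcal M_tu_t].
\]
Then $v$ is bounded. By \eqref{ito} and It\^o's formula it solves
\begin{equation}\label{parab}
\partial_tv=(\kappa+\nu)\Delta v-\dv\bigl((b+\sqrt{2\kappa}\,h)v\bigr),\qquad v_0=u_0 .
\end{equation}
The field under the divergence is square integrable. The $L^2$ theory of the heat
equation gives $\nabla v\in L^2([0,T]\times\T^d)$ and allows us to test against $v$.
The transport term drops out, because $\nabla|v|^2$ is square integrable and $b$ is
divergence-free. Thus
\begin{equation}\label{paraben}
\|v_t\|^2+2(\kappa+\nu)\int_0^t\|\nabla v_s\|^2ds=\|u_0\|^2 .
\end{equation}
If $u_0=0$, then $v=0$ for every $h$. The variables $\mathcal M_t$ span a dense
subspace of the square integrable functionals of $(B_s)_{s\le t}$, so $u=0$. This
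proves uniqueness.

By \eqref{un}, $\|u^n_t\|_{L^p}\le\|u_0\|_{L^p}$ for $p=2$ and $p=\infty$. Let $u$ be
a weak-$*$ limit of a subsequence in $L^\infty(\Omega\times\R_+\times\T^d)$. It has a
progressively measurable version. By convexity it obeys the same two bounds for
almost every $(\omega,t)$. As $b_n\to b$ in $L^2$, for each $t$ the integrated right
side of \eqref{ito} for $u^n$ converges weakly in $L^2(\Omega)$ to the same
expression for $u$. This provides continuous versions of the coefficients
$\hat u_t(m)$ that solve \eqref{ito}, with $\hat u^n_t(m)\to\hat u_t(m)$ weakly for
each $t$. By continuity the bounds hold for all $t$, almost surely. By uniqueness the
whole sequence converges, and the statement for general $g$ follows by density.
\end{proof}

\end{document}
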